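\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\Sh}{\mathcal O}
\newcommand{\Ce}{\mathcal C}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Opp}{Opp}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Growth of subgroups and amenability in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group acting properly and co-compactly on a CAT(0) space $X$. Suppose that $X$ is a cube complex, or that $X$ is geodesically complete and each of its irreducible factors admits a geometric action. The last condition is automatic if $X$ is irreducible or has a totally disconnected isometry group. We show that a subgroup has the same exponential growth rate as $G$ exactly when it is co-amenable. This extends the CAT($-1$) theorem of Coulon, Dal'Bo and Sambusetti to spaces of arbitrary rank, including irreducible lattices in products and exotic buildings. The result is quantitative and has a locally compact version, which yields a gap theorem of Corlette--Leuzinger type. The proof combines a Fatou theorem for conformal densities with the Hahn--Banach theorem.
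\end{abstract}

\tableofcontents

\section{Introduction}

Amenability can be detected by counting. If a discrete group $G$ acts properly by isometries on a metric space $X$ with base point $o$, its \emph{exponential growth rate} is
\[
\omega_G=\limsup_{r\to\infty}\frac1r\ln\#\{g\in G : d(o,go)\leq r\}.
\]
Building on Kesten's criterion \cite{Kes}, Grigorchuk \cite{Gri} and Cohen \cite{Coh} showed that a normal subgroup $N$ of a free group $G$, acting on its Cayley tree, satisfies $\omega_N=\omega_G$ precisely when $G/N$ is amenable. Brooks \cite{Bro} found a parallel statement for hyperbolic manifolds.

\medskip
The theory was then developed in negative curvature. Roblin \cite{Rob} proved that, in a CAT($-1$) space, amenability of the quotient forces equality of the growth rates. Converses were obtained by Stadlbauer \cite{Sta} and by Dougall and Sharp \cite{DS}. Coulon, Dal'Bo and Sambusetti \cite{CDS} treated arbitrary subgroups: if $G$ acts properly co-compactly on a CAT($-1$) space, or on a hyperbolic Cayley graph, then $\omega_H=\omega_G$ if and only if $H$ is \emph{co-amenable}, that is, $H\backslash G$ carries a $G$-invariant mean. Coulon, Dougall, Schapira and Tapie \cite{CDST} extended this to strongly positively recurrent actions on Gromov hyperbolic spaces.

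\medskip
For spaces containing flats, the literature offers partial results. Coulon \cite{Cou} proved Roblin's implication for normal subgroups when the action has a contracting element. Leuzinger \cite{Leu} and Quint \cite{Qui} carried Corlette's gap theorem \cite{Cor} over to higher rank Lie groups with property~(T). Co-amenable normal subgroups of discrete subgroups of Lie groups are studied in \cite{GT,DOT}.

Products show that the metric now matters. For the standard word metric, $\mathbf F_2\times\mathbf F_2$ and $\mathbf F_2\times\{1\}$ both have growth rate $\ln3$, although the quotient is free; see also \cite{SY}. For the CAT(0) metric on the product of the two trees, the rates become $\sqrt2\ln3$ and $\ln 3$. Our main result says that this is a general feature of CAT(0) metrics. An action of a discrete group is called \emph{geometric} if it is proper, co-compact and isometric.

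\begin{theo}\label{thm: main}
Let $G$ be a group acting geometrically on a proper CAT(0) space $X$. Suppose that
\begin{enumerate}
\item $X$ is a cube complex on which $G$ acts by automorphisms, or
\item $X$ is geodesically complete, and each of its irreducible factors admits a geometric action of some group. This condition on the factors is automatic if $X$ is irreducible or if $\Isom(X)$ is totally disconnected.
\end{enumerate}
Then a subgroup $H$ of $G$ satisfies $\omega_H=\omega_G$ if and only if it is co-amenable in $G$.
\end{theo}

The subgroup $H$ need not be normal. The group $G$ need not have a contracting element, nor split along the factors of $X$. Thus the theorem applies to the simple groups of Burger and Mozes, to the Leary--Minasyan groups acting on the product of a plane and a tree, and to co-compact lattices in exotic Euclidean buildings.

\medskip
We prove the theorem for the following class of actions. A \emph{rank one isometry} is a hyperbolic isometry whose axes bound no flat half-plane. Two of them are \emph{independent} if their axes have no common endpoint.

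\begin{defi}\label{def: standard}
A proper co-compact isometric action of $G$ on a proper CAT(0) space is \emph{standard} if $G$ preserves a non-empty closed convex subset together with a splitting of it as $E\times X_1\times\dots\times X_k$, possibly permuting the $X_i$, where $E$ has subexponential growth and each $X_i$ is
\begin{itemize}
\item a space with two independent rank one isometries, or
\item a symmetric space of non-compact type, or
\item a thick, locally finite, irreducible Euclidean building of dimension at least two.
\end{itemize}
\end{defi}

Geometric actions on CAT($-1$) spaces are standard. So are the actions in Theorem~\ref{thm: main} (Proposition~\ref{prop: standard}). In case~(i) this comes from the work of Caprace and Sageev \cite{CS}. In case~(ii) it comes from the recent proof of the rank rigidity conjecture \cite{RR}, and this is the only place where that preprint is used.

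The next statement is the core of the article. It allows $G$ to be locally compact, in which case $\omega_G$ is computed with the Haar measure. We write $\lambda_H$ for the representation of $G$ on $L^2(H\backslash G)$.

\begin{theo}[see Propositions~\ref{prop: hard} and \ref{prop: easy}]\label{thm: quantitative}
Let $G$ be a second countable, unimodular, locally compact group with a continuous standard action.
\begin{enumerate}
\item Given a compactly supported probability measure $\mu$ on $G$ and $\kappa\in(0,1)$, there is $\eta>0$ such that every discrete subgroup $H$ with $\|\lambda_H(\mu)\|\leq1-\kappa$ satisfies $\omega_H\leq\omega_G-\eta$.
\item Given $\eta>0$, there is a compactly supported probability measure $\mu$ on $G$ such that every discrete subgroup $H$ with $\omega_H\leq\omega_G-\eta$ satisfies $\|\lambda_H(\mu)\|\leq3/4$.
\end{enumerate}
In particular, a discrete subgroup $H$ is co-amenable in $G$ if and only if $\omega_H=\omega_G$.
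\end{theo}

The uniformity in $H$ determines which groups have a growth gap. A countable group has \emph{property (FM)} if each of its actions on a countable set that preserves a mean has a finite orbit. Property (T) implies property (FM).

\begin{theo}\label{thm: gap}
Let $G$ be a discrete group with a standard action, for instance as in Theorem~\ref{thm: main}. Then $\sup\{\omega_H : [G:H]=\infty\}<\omega_G$ if and only if $G$ has property (FM).
\end{theo}

For hyperbolic groups this is due to \cite{CDS,CDST,SY}. The locally compact version also covers non-uniform lattices, and extends the gap theorems of Corlette and Leuzinger to singular spaces.

\begin{coro}\label{cor: lattices}
Let $G$ be as in Theorem~\ref{thm: quantitative}, with property (T). There is $\eta>0$ such that every discrete subgroup $H$ of $G$ either is a lattice, and then $\omega_H=\omega_G$, or satisfies $\omega_H\leq\omega_G-\eta$.
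\end{coro}

One expects Theorem~\ref{thm: main} to hold for every geometric action on a CAT(0) space, and we do not prove this. Two situations are left. The first is that of higher rank spaces which are neither geodesically complete nor cube complexes; see \cite{RRI} for work on their structure. The second is that of a product in which some factor has no geometric action, so that the rank rigidity theorem does not apply to it. By \cite{CM}, such a product has both a Euclidean or symmetric factor and a factor whose isometry group is totally disconnected and non-discrete. In both situations our results apply as soon as the action is known to be standard.

\medskip
Here is an outline of the proof. Suppose that a probability measure $m$ on $G$ makes all the functions $g\mapsto e^{-\omega_Gb_\xi(go,o)}$ almost subharmonic, where $b_\xi$ runs over the Busemann cocycles. Then $g\mapsto e^{-sd(o,go)}$ is almost subharmonic outside a compact set, for $s$ close to $\omega_G$. A spectral gap for $\lambda_H(m)$ then bounds the twisted Poincar\'e series of \cite{CDST} at some $s<\omega_G$. The difficulty is to let the error tend to zero while $m$ keeps a \emph{fixed} proportion of a given measure $\mu$, and hence a fixed spectral gap. By duality, this amounts to a Harnack inequality for bounded conformal densities. We deduce it from a Fatou theorem: such a density is dominated, with the optimal constant, by one invariant density.

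To prove the Fatou theorem we isolate three properties of the directions of maximal growth. They hold in each kind of factor and pass to products. This is why we never need to know how $G$ sits in the product. The same properties control random walks with long steps, which gives the other implication (Appendix~\ref{sec: roblin}).

Several ideas are borrowed. Making a conformal density harmonic goes back to Furstenberg, and is done by Connell and Muchnik \cite{CoMu} in hyperbolic spaces. Differentiation along shadows is due to Sullivan \cite{Sul}, and Roblin \cite{Rob} proved a Fatou theorem for conformal densities in CAT($-1$) spaces. That Patterson--Sullivan measures select one direction of the Weyl chamber was shown by Albuquerque \cite{Alb} for symmetric spaces.

\section{Preliminaries}

\subsection{Non-positive curvature}

\paragraph{The boundary at infinity.}
Let $X$ be a proper CAT(0) space with base point $o$, and let $\bar X=X\cup\partial X$ be its visual compactification \cite{BH}. Balls are closed. For $\xi\in\partial X$, we denote by $\xi_t$ the point of the ray $[o,\xi)$ at distance $t$ from $o$. The distance between two unit speed rays is a convex function of time. It is non-decreasing if they have the same origin, and non-increasing if they have the same endpoint.

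The function $b_z(x,y)=d(x,z)-d(y,z)$ extends continuously to $z\in\bar X$. It is convex and $1$-Lipschitz in $x$. For $\xi\in\partial X$ and $t\geq0$, the projection of $y$ on the horoball $\{x: b_\xi(y,x)\geq t\}$ is the point $p$ of $[y,\xi)$ at distance $t$ from $y$. Hence
\begin{equation}\label{eq: projection}
b_\xi(y,x)\geq t\quad\Longrightarrow\quad d(x,p)^2\leq d(x,y)^2-t^2.
\end{equation}

\paragraph{Shadows.}
For $x\in\bar X$, $y\in X$ and $R\geq0$, the \emph{shadow} $\Sh_R(x,y)$ is the closed set of all $\xi\in\partial X$ joined to $x$ by a geodesic meeting $B(y,R)$. If $x\in X$ and $\xi\in\Sh_R(x,y)$, then $b_\xi(x,y)\geq d(x,y)-2R$. Moreover, for $x,y\in X$,
\begin{equation}\label{eq: shadows}
\zeta\in\Sh_{R'}(y,x)\quad\Longrightarrow\quad\Sh_R(\zeta,y)\subset\Sh_{2R+R'}(x,y).
\end{equation}
Indeed, take a line from $\zeta$ to $\xi$ through a point $y'\in B(y,R)$. The ray $[y',\zeta)$ contains a point $x'$ with $d(x,x')\leq R+R'$. As $[x',\xi)$ contains $y'$, the ray $[x,\xi)$ passes within $R+R'$ of $y'$.

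\paragraph{Group action.}
Unless stated otherwise, $G$ is a second countable, unimodular, locally compact group acting continuously, properly and co-compactly by isometries on $X$. Its Haar measure is written $\vol$ or $dg$. We put $|g|=d(o,go)$ and
\[
\omega_G=\limsup_{r\to\infty}\frac1r\ln\vol\{g:|g|\leq r\}.
\]
For each $R$, the quantity $\vol\{g: d(go,x)\leq R\}$ is bounded above independently of $x$. We fix $r_0$ such that, for $R=r_0$, it is also bounded below by a positive constant.

A \emph{net} is a maximal $1$-separated subset of $X$. Balls of a given radius contain boundedly many points of a net. Therefore every net has growth rate $\omega_G$, and this number is finite.

\subsection{Conformal densities}

A \emph{density of dimension $\omega$} is a family $\sigma=(\sigma_x)_{x\in X}$ of finite measures on $\partial X$ such that
\[
d\sigma_x(\xi)=e^{-\omega b_\xi(x,y)}\,d\sigma_y(\xi),\qquad\forall x,y\in X.
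\]
Any finite measure $\sigma_o$ extends uniquely to such a family. The density is \emph{bounded} if the total masses $\|\sigma_x\|$ are bounded. It is \emph{invariant} if $g_*\sigma_x=\sigma_{gx}$ for all $g$ and $x$. We always have
\begin{equation}\label{eq: density}
\sigma_y\leq e^{\omega d(x,y)}\sigma_x
\qquad\text{and}\qquad
\sigma_x(\Sh_R(x,y))\leq e^{2\omega R}e^{-\omega d(x,y)}\|\sigma_y\|.
\end{equation}
In particular, $\sigma$ is bounded as soon as its mass is bounded on the orbit of $o$.

\subsection{Co-amenability}

Let $H$ be a discrete subgroup of $G$. The group $G$ acts unitarily on $L^2(H\backslash G)$ by $[\lambda_H(g)f](Hx)=f(Hxg)$. The subgroup $H$ is co-amenable if and only if $\lambda_H$ almost has invariant vectors. If $\psi$ is a finite measure or an integrable function on $G$, we write $\lambda_H(\psi)$ for the corresponding integral of $\lambda_H$. Since $\lambda_H$ preserves positivity, $0\leq\psi\leq\psi'$ implies $\|\lambda_H(\psi)\|\leq\|\lambda_H(\psi')\|$.

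We fix a compact symmetric neighborhood of the identity that generates $G$, and denote by $\mu_0$ the normalized Haar measure on it. A unitary representation $\pi$ almost has invariant vectors if and only if $\|\pi(\mu_0)\|=1$. In that case $\|\pi(\mu)\|=1$ for every probability measure $\mu$ \cite[Appendix~G]{BHV}.

\section{Directions of maximal growth}\label{sec: principal}

\subsection{Principal densities}

Let $M$ be a closed subset of $\partial X$. Two points $\zeta,\xi\in M$ are \emph{opposite} if they have neighborhoods $U,V$ in $M$ such that, for some $R$, every pair in $U\times V$ is joined by a line meeting $B(o,R)$. This relation is open and does not depend on $o$. We write $\Opp(\zeta)$ for the set of points of $M$ opposite to $\zeta$. We also put
\[
D(z)=\max_{\xi\in M}b_\xi(o,z),\qquad\text{so that}\quad D(z)\leq d(o,z).
\]

\begin{defi}\label{def: principal}
A non-zero density $\nu$ of dimension $\omega>0$, with support $M$, is \emph{principal} if the following holds.
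\begin{enumerate}
\item[(P1)] There is $r_1$ such that $\Sh_{r_1}(y,x)$ meets $M$ whenever $y$ lies on a ray from $x$ to a point of $M$.
\item[(P2)] Any two points of $M$ have a common opposite.
\item[(P3)] For a net $Z$ and every $\varepsilon>0$, we have $\sum_{z\in Z}e^{-\omega D(z)-\varepsilon d(o,z)}<\infty$.
\end{enumerate}
\end{defi}

Condition (P3) depends neither on $Z$ nor on $o$. In the rest of this section, $\nu$ is a $G$-invariant principal density with $\|\nu_o\|=1$. Thus $M$ is $G$-invariant and $\|\nu_{go}\|=1$ for all $g\in G$.

\begin{lemm}\label{lem: support}
We have $\omega=\omega_G$. Every bounded density $\sigma$ of dimension $\omega$ is carried by $M$.
\end{lemm}

\begin{proof}
Condition (P3) gives $\omega_G\leq\omega$. The shadows $\Sh_1(o,z)$ with $z\in Z$ and $|d(o,z)-n|\leq1$ cover $\partial X$. By (\ref{eq: density}) each has $\nu_o$-measure $O(e^{-\omega n})$, whence $\omega_G\geq\omega$.

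Let $\xi\in\partial X\setminus M$. If $D(\xi_t)=t$, then by (\ref{eq: projection}) the point $\xi_t$ lies on a ray from $o$ to $M$. As $M$ is closed, this fails for some $t$. Moreover $D(\xi_t)/t$ is non-increasing, because each function $t\mapsto b_\zeta(o,\xi_t)$ is concave and vanishes at $0$. So for some rational $\delta>0$, the point $\xi$ belongs to $\Sh_1(o,z)$ for infinitely many $z$ in
\[
Z_\delta=\{z\in Z: D(z)\leq(1-\delta)d(o,z)\}.
\]
By (\ref{eq: density}) and (P3),
\[
\sum_{z\in Z_\delta}\sigma_o(\Sh_1(o,z))\leq C\sum_{z\in Z_\delta}e^{-\omega d(o,z)}\leq C\sum_{z\in Z}e^{-\omega D(z)-\omega\delta d(o,z)}<\infty.
\]
The Borel--Cantelli lemma gives $\sigma_o(\partial X\setminus M)=0$.
\end{proof}

\subsection{Large shadows}

For $\xi\in M$ and $n\in\N$, define the \emph{cell} of level $n$
\[
\Ce_R(\xi,n)=\{\xi'\in M: d(\xi_n,\xi'_n)\leq R\}.
\]
It contains $M\cap\Sh_{R/2}(o,\xi_n)$ and is contained in $\Sh_R(o,\xi_n)$. By convexity, cells shrink to their centers as $n\to\infty$, uniformly in $\xi$. For the same reason, if $\Ce_R(\xi',n')$ meets $\Ce_R(\xi,n)$ and $n'\geq n$, then
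\begin{equation}\label{eq: engulf}
\Ce_R(\xi',n')\subset\Ce_{3R}(\xi,n).
\end{equation}
If $\sigma$ is a bounded density of dimension $\omega$, then (\ref{eq: density}) gives
\begin{equation}\label{eq: upper}
\sigma_o(\Ce_R(\xi,n))\leq C(\sigma,R)\,e^{-\omega n}.
\end{equation}

\begin{lemm}\label{lem: zoom}
Given $R\geq 0$, put $\hat R=4R+4r_0+2r_1$. Let $\xi\in M$, $n\in\N$ and $g\in G$ with $d(go,\xi_n)\leq r_0$. There is $\zeta\in M$ such that $g\big(M\cap\Sh_R(\zeta,o)\big)\subset\Ce_{\hat R}(\xi,n)$.
\end{lemm}

\begin{proof}
By (P1), there is $\zeta\in M$ with $g\zeta\in\Sh_{r_1}(\xi_n,o)\subset\Sh_{r_0+r_1}(go,o)$. By (\ref{eq: shadows}),
\[
g\,\Sh_R(\zeta,o)=\Sh_R(g\zeta,go)\subset\Sh_{2R+r_0+r_1}(o,go)\subset\Sh_{\hat R/2}(o,\xi_n).\qedhere
\]
\end{proof}

\begin{lemm}\label{lem: weak}
There are $R_0,c_0>0$ such that $\nu_o\big(\Sh_{R_0}(\zeta,o)\cap\Opp(\zeta')\big)\geq c_0$ for all $\zeta,\zeta'\in M$. Consequently, for all $R\geq\hat R_0$, all $\xi,\zeta'\in M$ and all $n\in\N$,
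\begin{equation}\label{eq: lower}
\nu_o\big(\Ce_R(\xi,n)\cap\Opp(\zeta')\big)\geq c_0\,e^{-\omega(n+r_0)}.
\end{equation}
\end{lemm}

\begin{proof}
Fix a pair in $M\times M$ and a common opposite of its two points. This opposite has an open neighborhood $V$ in $M$ such that, for some $R$, we have $V\subset\Sh_R(\zeta,o)\cap\Opp(\zeta')$ for all $(\zeta,\zeta')$ near the given pair. Since $M$ is the support of $\nu_o$, we have $\nu_o(V)>0$. The first assertion follows from the compactness of $M\times M$.

For the second, take $g$ and $\zeta$ as in Lemma~\ref{lem: zoom}. The set in (\ref{eq: lower}) contains $g\big(\Sh_{R_0}(\zeta,o)\cap\Opp(g^{-1}\zeta')\big)$, whose $\nu_{go}$-measure is at least $c_0$. Now apply (\ref{eq: density}), with $|g|\leq n+r_0$.
\end{proof}

\begin{lemm}\label{lem: lebesgue}
Let $R\geq\hat R_0$ and $f\in L^1(\nu_o)$. For $\nu_o$-almost every $\xi$,
\[
\lim_{n\to\infty}e^{\omega n}\int_{\Ce_R(\xi,n)}|f-f(\xi)|\,d\nu_o=0.
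\]
\end{lemm}

\begin{proof}
This holds for continuous $f$, by (\ref{eq: upper}). Since continuous functions are dense in $L^1(\nu_o)$, it suffices to prove a weak type $(1,1)$ bound for the maximal function $f^*(\xi)=\sup_ne^{\omega n}\int_{\Ce_R(\xi,n)}|f|\,d\nu_o$.

The set $\{f^*>s\}$ is covered by the cells $\Ce_R(\xi,n)$ on which the integral of $|f|$ exceeds $se^{-\omega n}$. Select a disjoint subfamily $\Ce_R(\xi^j,n_j)$ greedily, by increasing level. By (\ref{eq: engulf}), the cells $\Ce_{3R}(\xi^j,n_j)$ cover $\{f^*>s\}$. By (\ref{eq: upper}), $\nu_o\{f^*>s\}\leq C\sum_je^{-\omega n_j}\leq C\|f\|_1/s$.
\end{proof}

\begin{prop}\label{prop: large}
For every $\varepsilon>0$ there is $R$ such that $\nu_o(\Sh_R(\zeta,o))\geq1-\varepsilon$ for all $\zeta\in M$.
\end{prop}

\begin{proof}
Let $\zeta\in M$, and apply Lemma~\ref{lem: lebesgue} to the indicator function of $\Opp(\zeta)$. By (\ref{eq: lower}), its conclusion fails at every point of $M\setminus\Opp(\zeta)$. Hence $\Opp(\zeta)$ has full measure, and contains a compact set $K$ with $\nu_o(K)\geq1-\varepsilon$. Covering $K$ by finitely many of the neighborhoods in the definition of opposition, we find $R$ such that $K\subset\Sh_R(\zeta',o)$ for all $\zeta'\in M$ near $\zeta$. We conclude by the compactness of $M$.
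\end{proof}

\subsection{A Fatou theorem}

In the next statement $\sigma$ is not assumed to be invariant. The exact value of the constant will be essential.

\begin{theo}\label{thm: fatou}
Let $\sigma$ be a density of dimension $\omega$ such that $A=\sup_{g\in G}\|\sigma_{go}\|$ is finite. Then $\sigma_x\leq A\nu_x$ for all $x\in X$.
\end{theo}

\begin{proof}
By Lemma~\ref{lem: support}, $\sigma_o$ is carried by $M$. Let $K\subset M$ be compact, let $V$ be an open neighborhood of $K$, and put $R=\hat R_0$. For $n$ large, all cells $\Ce_R(\xi,n)$ with $\xi\in K$ lie in $V$. Choose a maximal disjoint family of them. By (\ref{eq: lower}) it has at most $Ce^{\omega n}\nu_o(V)$ members. By (\ref{eq: engulf}) and (\ref{eq: upper}) we get $\sigma_o(K)\leq C'\nu_o(V)$, where $C'$ does not depend on $K$ or $V$. Thus $\sigma_o=f\nu_o$ for some bounded function $f\geq0$. By conformality, $\sigma_x=f\nu_x$ for every $x$.

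Let $\varepsilon>0$, and let $R\geq R_0$ be given by Proposition~\ref{prop: large}. For $\xi\in M$ and $n\in\N$, choose $g$ with $d(go,\xi_n)\leq r_0$. By Lemma~\ref{lem: zoom}, the cell $\Ce=\Ce_{\hat R}(\xi,n)$ satisfies $\nu_{go}(\Ce)\geq1-\varepsilon$. Therefore
\[
A\geq\int_{\Ce}f\,d\nu_{go}\geq(1-\varepsilon)f(\xi)-e^{\omega(n+r_0)}\int_{\Ce}|f-f(\xi)|\,d\nu_o.
\]
Let $n\to\infty$. Lemma~\ref{lem: lebesgue} gives $(1-\varepsilon)f\leq A$ almost everywhere, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Standard actions}

We now build a principal density for each standard action, and check that the actions of Theorem~\ref{thm: main} are standard. In the first two subsections, $Y$ is a proper CAT(0) space whose isometry group $L$ acts co-compactly.

\subsection{Rank one factors}

Let $a$ be a rank one isometry of $Y$, and let $a^\pm$ be the endpoints of its axes. We use the following two facts \cite[Lemmas~III.3.1 and~III.3.3]{Bal}.
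\begin{itemize}
\item The points $a^-$ and $a^+$ have neighborhoods $U,V$ in $\bar Y$ such that every pair in $U\times V$ is joined by a geodesic meeting a fixed ball.
\item For every $z\in\bar Y\setminus\{a^\mp\}$, the sequence $a^{\pm n}z$ converges to $a^\pm$.
\end{itemize}
If $z\neq a^+$, then $z\in a^nU$ for some $n$. So the first fact remains true when $a^-$ is replaced by any $z\in\bar Y\setminus\{a^+\}$.

\begin{lemm}\label{lem: rank one}
If $Y$ has two independent rank one isometries $a_1,a_2$, then it carries an $L$-invariant principal density.
\end{lemm}

\begin{proof}
By the above and the compactness of $\bar Y$, there is $r$ such that, for each $z\in Y$, one of the rays $[z,a_1^\pm)$ meets $B(o,r)$. By co-compactness there is $r_1$ with the following property.
\begin{center}
$(\ast)$\quad For all $x,y\in Y$, some ray from $y$ to a point of $L\{a_1^-,a_1^+\}$ meets $B(x,r_1)$.
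\end{center}
In particular $L\{a_1^-,a_1^+\}$ is dense in $\partial Y$. By the second fact and independence, every non-empty closed invariant subset of $\partial Y$ contains $a_1^\pm$. Thus $L$ acts minimally on $\partial Y$.

We use Patterson's construction, in the form given by Burger and Mozes \cite{BM}. Let $N(t)$ be the maximal number of points of a fixed net in a ball of radius $t$, and let $\omega$ be its growth rate. The function $N(t+2)$ is submultiplicative, so $N(t+2)\geq e^{\omega t}$. Let $m$ be the image in $Y$ of a left Haar measure of $L$ under the orbit map. Then $P(s)=\int e^{-sd(o,y)}dm(y)$ is finite for $s>\omega$, and tends to infinity as $s\downarrow\omega$. Along a suitable sequence $s\downarrow\omega$, the measures $P(s)^{-1}e^{-sd(x,\cdot)}m$ therefore converge to a non-zero invariant density $\nu$ of dimension $\omega$. Its support is $M=\partial Y$, by minimality. If $\omega$ were zero, $\nu_o$ would be $L$-invariant, hence carried both by $\{a_1^\pm\}$ and by $\{a_2^\pm\}$. This is impossible, so $\omega>0$.

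Property $(\ast)$ gives (P1). It also gives $D(z)\geq d(o,z)-2r_1$, whence (P3). Finally, given $\zeta,\zeta'\in\partial Y$, one of the four points $a_1^\pm,a_2^\pm$ differs from both, and is therefore opposite to both. This is (P2).
\end{proof}

\subsection{Symmetric spaces and buildings}

Let $Y$ be a symmetric space or a building as in Definition~\ref{def: standard}. The chambers at infinity form a compact space $\Omega$, and they are the chambers of a thick spherical building. Let $\mathfrak a^+$ be the closed Weyl chamber of the model flat. We denote by $v(x,y)\in\mathfrak a^+$ the vector distance, and by $h_c(x,y)$ the vector-valued Busemann cocycle of $c\in\Omega$.

There is a canonical vector $\varrho$ in the interior of $\mathfrak a^+$, fixed by the opposition involution, with the following two properties.
\begin{itemize}
\item For $v\in\mathfrak a^+$, a net has $O(e^{\langle\varrho,v\rangle})$ points $z$ with $|v(o,z)-v|\leq1$.
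\item The harmonic measures $\nu_x$ on $\Omega$ have full support, are $L$-equivariant, and satisfy $d\nu_y(c)=e^{\langle\varrho,h_c(x,y)\rangle}d\nu_x(c)$.
\end{itemize}
For a symmetric space, $\varrho$ is the sum of the positive roots with multiplicities; see \cite[Chapter~I, \S5]{Hel}. Our buildings are regular \cite{Par1}, and for them $e^{\langle\varrho,v\rangle}$ is the product of the thickness parameters along the translation $v$; see \cite{Par2}, in particular Theorem~3.17. In that reference $x$ and $y$ range over an $L$-invariant set of special vertices. We take $o$ in this set, and define $\nu_x$ at the other points by the formula above.

\begin{lemm}\label{lem: higher}
The space $Y$ carries an $L$-invariant principal density.
\end{lemm}

\begin{proof}
Put $\omega=|\varrho|$. Sending a chamber $c$ to its point $\xi$ in the direction $\varrho$ identifies $\Omega$ with a closed invariant subset $M$ of $\partial Y$. Since $\langle\varrho,h_c(x,y)\rangle=\omega b_\xi(x,y)$, the family $\nu$ becomes an invariant density of dimension $\omega$ with support $M$.

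A ray ending in $M$ lies in an apartment. It extends there to a line whose other endpoint is also in $M$, because $\varrho$ is fixed by the opposition involution. This gives (P1). Every $z\in Y$ lies in a Weyl sector based at $o$, so $\omega D(z)\geq\langle\varrho,v(o,z)\rangle$. With the counting estimate, this gives (P3).

In a thick spherical building, two chambers $c_1,c_2$ have a common opposite chamber. Indeed, among the chambers opposite to $c_1$, take $c$ farthest from $c_2$. If $c$ were not opposite to $c_2$, it would have a panel whose other chambers are all farther from $c_2$. By thickness, one of these would be opposite to $c_1$, a contradiction.

To get (P2), it remains to see that opposite chambers give opposite points $\zeta,\xi$ of $M$. In a symmetric space, the pairs of opposite chambers form an open orbit of the identity component of $L$. Nearby pairs are thus images of $(\zeta,\xi)$ under isometries close to the identity, and the claim follows. In a building, take a special vertex $x$ in the apartment containing both chambers. The rays $[x,\zeta)$ and $[x,\xi)$ make an angle $\pi$. The initial direction of $[x,\xi')$ depends continuously on $\xi'\in M$ and takes finitely many values, so it is locally constant. Hence all nearby pairs are joined by a line through $x$.
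\end{proof}

\subsection{Products}

\begin{prop}\label{prop: product}
Let $G$ act on $X=E\times X_1\times\dots\times X_k$ as in Definition~\ref{def: standard}, with $k\geq1$. Then $X$ carries a $G$-invariant principal density.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem: rank one} and \ref{lem: higher}, each $X_i$ has an $\Isom(X_i)$-invariant principal density $\nu^i$, of dimension $\omega_i$ and support $M_i$. We make the same choice on isometric factors. Put $\omega=(\sum_i\omega_i^2)^{1/2}$.

To $(\xi^1,\dots,\xi^k)\in\prod_iM_i$ we associate the endpoint $\xi$ of a ray which is constant in $E$, and moves toward $\xi^i$ with speed $\omega_i/\omega$ in $X_i$. This identifies $\prod_iM_i$ with a closed subset $M$ of $\partial X$, and
\[
\omega\,b_\xi(x,y)=\sum_i\omega_i\,b_{\xi^i}(x_i,y_i).
\]
Hence $\nu_x=\bigotimes_i\nu^i_{x_i}$ is a $G$-invariant density of dimension $\omega$ with support $M$.

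Conditions (P1) and (P2) are obtained by running along the rays and lines found in the factors, with speeds $\omega_i/\omega$. We also have $\omega D(z)=\sum_i\omega_iD_i(z_i)$. So the series in (P3) is bounded, up to a constant, by the product of the corresponding series of the $X_i$, with $\varepsilon'=\varepsilon/(k+1)$ in place of $\varepsilon$, and of the sum of $e^{-\varepsilon'd(o,\cdot)}$ over a net of $E$. This last sum is finite because $E$ has subexponential growth.
\end{proof}

\subsection{Rank rigidity}

\begin{theo}[{\cite[Theorem~A]{RR}}]\label{thm: RR}
Let $Y$ be a locally compact, geodesically complete CAT(0) space with more than one point, admitting a geometric group action. Then $Y$ contains a periodic geodesic of rank one, or is a symmetric space or a Euclidean building of higher rank, or is a non-trivial metric product.
\end{theo}

\begin{lemm}\label{lem: td}
Let a discrete group $G$ act geometrically on $X_1\times\dots\times X_k$ through $L_1\times\dots\times L_k$, where each $L_i$ is a closed, totally disconnected subgroup of $\Isom(X_i)$. Then for each $i$, some subgroup of $G$ acts geometrically on $X_i$.
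\end{lemm}

\begin{proof}
Let $U$ be a compact open subgroup of $\prod_{j\neq i}L_j$. The image of $G$ is a co-compact lattice in $\prod_j L_j$, so it meets the open subgroup $L_i\times U$ in a co-compact lattice. As $U$ is compact, the preimage of $L_i\times U$ in $G$ acts geometrically on $X_i$.
\end{proof}

\begin{prop}\label{prop: standard}
The actions in Theorem~\ref{thm: main} are standard. In case (ii), the condition on the factors holds whenever $\Isom(X)$ is totally disconnected.
\end{prop}

\begin{proof}
We may assume that $G$ is infinite. Recall that a group acting geometrically with a rank one element either is virtually cyclic or contains two independent rank one elements \cite{BF}.

\emph{Cube complexes.} We use three results of \cite{CS}. The group $G$ preserves a convex subcomplex on which it acts essentially (Proposition~3.5). This subcomplex is canonically a product of irreducible cube complexes (Proposition~2.6). A co-compact essential action on an unbounded, irreducible, locally finite CAT(0) cube complex has a rank one element (Theorem~6.3).

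A finite index subgroup of $G$ preserves each factor, and the automorphism groups of the factors are totally disconnected. By Lemma~\ref{lem: td}, each factor has a geometric action by automorphisms. This action is essential, since the factor is. So each factor has linear growth or two independent rank one isometries. We let $E$ be the product of the factors of linear growth.

\emph{Geodesically complete spaces.} By the de Rham decomposition \cite{FL}, we have $X=\R^n\times X_1\times\dots\times X_k$, where each $X_i$ is irreducible and is neither a point nor a line. Isometries preserve this splitting up to permuting the $X_i$. If $\Isom(X)$ is totally disconnected, then $n=0$ and Lemma~\ref{lem: td} applies to a finite index subgroup of $G$. This proves the second assertion.

Now apply Theorem~\ref{thm: RR} to each $X_i$. Suppose that $X_i$ has a periodic rank one geodesic. The acting group is not virtually cyclic, since a geodesically complete space with two points at infinity is a line. So $X_i$ has two independent rank one isometries. If $X_i$ is a symmetric space, it is of non-compact type. Finally, an irreducible Euclidean building of dimension at least two is a cone, or a thick simplicial building, or branches densely \cite{KW}. Co-compactness excludes the first case and properness the last. Properness also gives local finiteness.
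\end{proof}

\section{Spectral gap and Poincar\'e series}

\subsection{The data}

In the next two subsections, and in Appendix~\ref{sec: roblin}, we assume that $X$ carries a $G$-invariant principal density $\nu$ with $\|\nu_o\|=1$. Its support is $M$. Its dimension is $\omega=\omega_G$, by Lemma~\ref{lem: support}.

\subsection{An almost harmonic measure}

\begin{prop}\label{prop: harmonic}
Let $\mu$ be a compactly supported probability measure on $G$. Let $c\in(0,1/2]$ be such that $c\leq e^{-\omega|g|}$ on the support of $\mu$. For every $\varepsilon>0$, there is a finitely supported probability measure $\mu'$ such that $m=c\mu+(1-c)\mu'$ satisfies
\[
\int_Ge^{-\omega b_\xi(go,o)}\,dm(g)>1-\varepsilon,\qquad\forall\xi\in\partial X.
\]
\end{prop}

\begin{proof}
As $\mu'$ varies, the left-hand side describes a convex subset of $C(\partial X)$. Suppose that it misses the open convex set of functions that are everywhere larger than $1-\varepsilon$. The Hahn--Banach theorem provides a non-zero separating functional. It is positive, since the second set is stable under adding non-negative functions. We may thus take it to be a probability measure $\sigma_o$.

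Let $\sigma$ be the associated density of dimension $\omega$, and put $u(g)=\|\sigma_{go}\|$. Choosing Dirac masses for $\mu'$, we see that $A=\sup u$ is finite and that
\begin{equation}\label{eq: dual}
c\int u\,d\mu+(1-c)A\leq1-\varepsilon.
\end{equation}
By Theorem~\ref{thm: fatou}, $A\nu-\sigma$ is a density of dimension $\omega$. Its mass is $A-1$ at $o$, and $A-u(g)$ at $go$. So (\ref{eq: density}) yields the Harnack inequality
\[
A-u(g)\leq e^{\omega|g|}(A-1).
\]
Hence $c\int(A-u)\,d\mu\leq A-1$. The left-hand side of (\ref{eq: dual}) equals $A-c\int(A-u)\,d\mu$, so it is at least $1$. This is a contradiction.
\end{proof}

\subsection{Twisted Poincar\'e series of a subgroup}

\begin{prop}\label{prop: hard}
Let $\mu$ be a compactly supported probability measure on $G$, and let $\kappa\in(0,1)$. There is $\eta>0$ such that $\omega_H\leq\omega-\eta$ for every discrete subgroup $H$ with $\|\lambda_H(\mu)\|\leq1-\kappa$.
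\end{prop}

\begin{proof}
Take $c$ as in Proposition~\ref{prop: harmonic}, put $\varepsilon=c\kappa/3$, and let $m$ be the resulting measure. The function $z\mapsto\int e^{-\omega b_z(go,o)}dm(g)$ is continuous on $\bar X$, so it exceeds $1-\varepsilon$ on a neighborhood of $\partial X$. Hence there is a compact set $B\subset G$ such that
\begin{equation}\label{eq: subharmonic}
\int e^{-\omega(|g^{-1}w|-|w|)}\,dm(g)\geq1-\varepsilon,\qquad\forall w\in G\setminus B.
\end{equation}
Let $\ell$ be the maximum of $|g|$ on the support of $m$. Choose $\eta\in(0,\omega)$ such that $e^{-\eta\ell}(1-\varepsilon)\geq1-2\varepsilon$. None of these choices involves $H$.

For $N\in\N$, define
\[
\psi_N(w)=\exp\big(-\omega|w|+\eta\min\{|w|,\,2N-|w|\}\big).
\]
This function is at most $1$. It is integrable, because it decays like $e^{-(\omega+\eta)|w|}$. The minimum is a $1$-Lipschitz function of $|w|$, so (\ref{eq: subharmonic}) gives
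\[
(1-2\varepsilon)\psi_N\leq m*\psi_N+\mathbf 1_B.
\]
Let $H$ be a discrete subgroup with $\|\lambda_H(\mu)\|\leq1-\kappa$. Then $\|\lambda_H(m)\|\leq1-c\kappa=1-3\varepsilon$, and therefore
\[
(1-2\varepsilon)\|\lambda_H(\psi_N)\|\leq(1-3\varepsilon)\|\lambda_H(\psi_N)\|+\vol(B).
\]
Thus $\|\lambda_H(\psi_N)\|\leq\vol(B)/\varepsilon$ for every $N$.

Let $U$ be a compact neighborhood of the identity whose translates $hU$, for $h\in H$, are disjoint. Let $f$ be the indicator function of its image in $H\backslash G$. Then
\[
\langle\lambda_H(\psi_N)f,f\rangle=\sum_{h\in H}\int_U\int_U\psi_N(u^{-1}hu')\,du\,du'\geq c'\sum_{h\in H,\ |h|\leq N}e^{-(\omega-\eta)|h|},
\]
where $c'>0$ does not depend on $N$. So the Poincar\'e series of $H$ converges at $\omega-\eta$, and $\omega_H\leq\omega-\eta$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm: quantitative}]
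Growth rates do not depend on the base point, so we may replace $X$ by the invariant convex subset $E\times X_1\times\dots\times X_k$.

If $k=0$, then $G$ has subexponential growth and is amenable. Every discrete subgroup is then co-amenable and has growth rate $0=\omega_G$, and all the assertions hold.

If $k\geq1$, Proposition~\ref{prop: product} provides an invariant principal density. Then (i) is Proposition~\ref{prop: hard} and (ii) is Proposition~\ref{prop: easy}. If $H$ is not co-amenable, then $\|\lambda_H(\mu_0)\|<1$, and (i) gives $\omega_H<\omega_G$. If $H$ is co-amenable, then $\|\lambda_H(\mu)\|=1$ for every $\mu$, and (ii) gives $\omega_H\geq\omega_G$. The reverse inequality always holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The action is standard by Proposition~\ref{prop: standard}, so Theorem~\ref{thm: quantitative} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: gap}]
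Suppose that $\omega_H\leq\omega_G-\eta$ for all subgroups $H$ of infinite index, and let $\mu$ be given by Theorem~\ref{thm: quantitative}(ii). The permutation representation of an action without finite orbits is a direct sum of such $\lambda_H$. So $\mu$ acts on it with norm at most $3/4$, and the action preserves no mean.

Conversely, suppose that there are subgroups $H_j$ of infinite index with $\omega_{H_j}\to\omega_G$. By Theorem~\ref{thm: quantitative}(i), $\|\lambda_{H_j}(\mu_0)\|\to1$. The action on $\bigsqcup_jH_j\backslash G$ therefore preserves a mean, and it has no finite orbit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: lattices}]
The representation $\lambda_H$ has a non-zero invariant vector exactly when $H$ is a lattice. In that case $H$ is co-amenable, so $\omega_H=\omega_G$. The direct sum of the $\lambda_H$ over all the other discrete subgroups has no non-zero invariant vector. By property (T), $\mu_0$ acts on it with norm less than $1$. We conclude with Theorem~\ref{thm: quantitative}(i).
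\end{proof}

\appendix

\section{Roblin's theorem in arbitrary rank}\label{sec: roblin}

As in \cite[Appendix~B]{CDS}, we use random walks with long steps. In higher rank the steps must be taken in the directions of maximal growth. The counting argument based on thin triangles is replaced by an idea from Kaimanovich's ray criterion \cite{Kai}: a typical trajectory can be almost recovered from its endpoint.

Put $R_1=r_0+r_1$. For $n\in\N$, let $S_n$ be the set of all $g\in G$ such that $\big||g|-n\big|\leq r_0$ and such that both $\Sh_{R_1}(o,go)$ and $\Sh_{R_1}(go,o)$ meet $M$. This set is compact and symmetric.

\begin{lemm}\label{lem: sphere}
There is $c_1>0$ such that $\vol(S_n)\geq c_1e^{\omega n}$ for all $n$. Let $\beta_n$ be the normalized Haar measure on $S_n$. For every $p>0$ there is $T\geq0$ such that, for all $n\in\N$ and $\zeta\in M$,
\[
\beta_n\{g: b_\zeta(go,o)<n-T\}\leq p.
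\]
\end{lemm}

\begin{proof}
If $\xi\in M$ and $d(go,\xi_n)\leq r_0$, then $g\in S_n$ by (P1). By Fubini's theorem and (\ref{eq: density}),
\[
\int_M\vol\{g: d(go,\xi_n)\leq r_0\}\,d\nu_o(\xi)\leq\int_{S_n}\nu_o(\Sh_{r_0}(o,go))\,dg\leq Ce^{-\omega n}\vol(S_n).
\]
The left-hand side is bounded below by the choice of $r_0$. This proves the first assertion.

Put $R_2=2R_0+R_1$. By (\ref{eq: shadows}) and Lemma~\ref{lem: weak}, each $g\in S_n$ satisfies $\nu_{go}(\Sh_{R_2}(o,go))\geq c_0$, hence $\nu_o(\Sh_{R_2}(o,go))\geq c_0e^{-\omega(n+r_0)}$. On the other hand, if $g\in S_n$ and $\xi\in\Sh_{R_2}(o,go)$, then $d(go,\xi_n)\leq2R_2+r_0$. For fixed $\xi$, these elements $g$ form a set of bounded Haar measure. By Fubini's theorem and the first assertion, there is $C_1$ such that for every $n$ and every Borel set $F\subset\partial X$,
\begin{equation}\label{eq: fubini}
\beta_n\{g:\Sh_{R_2}(o,go)\subset F\}\leq C_1\nu_o(F).
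\end{equation}
Let $R$ be given by Proposition~\ref{prop: large} for $\varepsilon=p/C_1$, and take $F=\partial X\setminus\Sh_R(\zeta,o)$.

Suppose that $g\in S_n$ is not in the set of (\ref{eq: fubini}). Then there is $\xi\in\Sh_{R_2}(o,go)$ and a line $\gamma$ from $\zeta$ to $\xi$ with $d(o,\gamma(0))\leq R$. Choose $t$ such that $d(\xi_t,go)\leq R_2$. Then $t\geq n-r_0-R_2$ and $d(\gamma(t),go)\leq R+R_2$. Since $b_\zeta(\gamma(t),\gamma(0))=t$, we obtain $b_\zeta(go,o)\geq n-T$ with $T=2R+2R_2+r_0$.
\end{proof}

\begin{prop}\label{prop: easy}
For every $\eta>0$ there is $n$ such that every discrete subgroup $H$ with $\|\lambda_H(\beta_n)\|>3/4$ satisfies $\omega_H>\omega-\eta$.
\end{prop}

\begin{proof}
Choose $\theta\in(0,1)$ such that $(1-\theta)^2\omega>\omega-\eta$, and $p>0$ such that $p^\theta\leq1/4$. Let $T$ be given by Lemma~\ref{lem: sphere}. Fix $\zeta\in M$, and let $n>T$ be a large integer.

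Let $W_i=g_1\cdots g_i$ be the random walk with independent steps of law $\beta_n$. Call the $i$-th step \emph{good} if $b_\zeta(W_io,W_{i-1}o)\geq n-T$, and \emph{bad} otherwise. By Lemma~\ref{lem: sphere}, applied to $W_{i-1}^{-1}\zeta\in M$, each step is bad with conditional probability at most $p$ given the past. Let $\mathcal G_N$ be the event that fewer than $\theta N$ of the first $N$ steps are bad. Then
\begin{equation}\label{eq: deviation}
1-\mathbf P(\mathcal G_N)\leq2^Np^{\theta N}\leq2^{-N}.
\end{equation}

\emph{Density of the endpoint.} Suppose that $W_i=w$ and that the $i$-th step is good. By (\ref{eq: projection}), $W_{i-1}o$ lies in the ball of radius
\[
\sqrt{(n+r_0)^2-(n-T)^2}=O(\sqrt n)
\]
around the point of $[wo,\zeta)$ at distance $n-T$ from $wo$. So $g_i^{-1}$ lies in a set of Haar measure $e^{O(\sqrt n)}$ that depends only on $w$. For $n$ large, such a set has $\beta_n$-measure at most $q=e^{-(1-\theta)\omega n}$.

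Now prescribe which of the first $N$ steps are good. Restrict the law of $W_i$ to the event that the first $i$ steps follow this pattern, and let $\varphi_i$ be its density with respect to the Haar measure. By unimodularity, $\varphi_i(w)$ is the integral of $\varphi_{i-1}(wg^{-1})\,d\beta_n(g)$ over those $g$ for which the step from $wg^{-1}$ to $w$ is of the prescribed kind. Since $\beta_n$ is symmetric, we get $\|\varphi_i\|_\infty\leq q\|\varphi_{i-1}\|_\infty$ for a good step, and $\|\varphi_i\|_\infty\leq\|\varphi_{i-1}\|_\infty$ for a bad one. Moreover $\varphi_1$ is bounded. Summing over the patterns, we find $C$, independent of $N$, such that for every Borel set $F\subset G$,
\begin{equation}\label{eq: endpoint}
\mathbf P(\{W_N\in F\}\cap\mathcal G_N)\leq C\,2^Nq^{(1-\theta)N}\vol(F).
\end{equation}

\emph{Returns to $H$.} Suppose that $\|\lambda_H(\beta_n)\|>3/4$. There is a bounded, non-negative unit vector $f\in L^2(H\backslash G)$, supported in the image of a compact set $K\subset G$, such that $\|\lambda_H(\beta_n)f\|\geq3/4$. The operator $\lambda_H(\beta_n)$ is self-adjoint. So for even $N$, the spectral theorem and Jensen's inequality give
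\[
(3/4)^N\leq\langle\lambda_H(\beta_n)^Nf,f\rangle\leq\|f\|_1\|f\|_\infty\,\sup_{k\in K}\mathbf P(W_N\in k^{-1}HK).
\]
Since $|W_N|\leq(n+r_0)N$, only the elements of $H_N=\{h\in H:|h|\leq(n+r_0)N+2\max_K|\cdot|\}$ contribute. Each set $k^{-1}hK$ has Haar measure $\vol(K)$. By (\ref{eq: deviation}) and (\ref{eq: endpoint}), there is $C'$ such that for all even $N$,
\[
(3/4)^N\leq C'\left(2^{-N}+2^Ne^{-(1-\theta)^2\omega nN}\,\#H_N\right).
\]
Letting $N\to\infty$, we obtain
\[
(n+r_0)\,\omega_H\geq(1-\theta)^2\omega n-\ln(8/3).
\]
For $n$ large enough, independently of $H$, this gives $\omega_H>\omega-\eta$.
\end{proof}

\end{document}
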